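# An exotic holomorphic embedding of ℂ in ℂ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a proper holomorphic embedding of $\mathbb C$ in $\mathbb C^2$ that is topologically unknotted but smoothly knotted. This answers the remaining, holomorphic, case of a problem of Gompf and strengthens Teng's theorem on exotic Lagrangian planes. We also construct a topologically knotted proper holomorphic embedding of $\mathbb C$ in $\mathbb C^2$, answering a question from Kirby's problem list.

## 1. Introduction

A smooth properly embedded plane in $\mathbb R^4$ is *exotic* if an ambient topological isotopy carries it to the standard plane but no diffeomorphism of $\mathbb R^4$ does.

**Previous results.** The first exotic planes are due to Freedman and Gompf. Gompf [Go] constructed uncountably many, and asked whether one can be Lagrangian, symplectic or holomorphic (Problem 6.14). Teng [Te] constructed one that can be made Lagrangian or symplectic, and left the holomorphic case open. Eli [El] showed that the branched double cover of Teng's plane is a Stein exotic $\mathbb R^4$.

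Polynomial embeddings $\mathbb C\to\mathbb C^2$ are standard [AM]. Baader, Kutzschebauch and Wold [BKW] found topologically knotted proper holomorphic embeddings of the unit disc. Hayden [Ha] found exotic pairs of complex curves in $\mathbb C^2$, which are not topologically standard planes. The survey [FK] discusses Kirby's question of whether a proper holomorphic embedding of $\mathbb C$ can be knotted, and the question of whether one of the disc can be unknotted. To my knowledge both have remained open.

**New results.**

**Theorem A.** *There is a proper holomorphic embedding $\mathbb C\to\mathbb C^2$ whose image is an exotic plane. The double cover of $\mathbb C^2$ branched along it is homeomorphic but not diffeomorphic to $\mathbb R^4$. The same holds with $\mathbb C$ replaced by the unit disc.*

A complex curve is symplectic and area-minimizing. It is also Lagrangian for $\operatorname{Re}(dz\wedge dw)$, which a rotation of $\mathbb R^4$ takes to the standard symplectic form. So Theorem A contains Teng's existence theorem and its symplectic version, and it gives a special Lagrangian exotic plane.

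**Theorem B.** *There is a proper holomorphic embedding $\mathbb C\to\mathbb C^2$ whose complement has nonabelian fundamental group.*

We do not use Teng's example, and we do not determine how many smooth types of holomorphic planes exist.

**Method.** Our curve is a coordinate axis $L$ inside a domain $\Omega\cong\mathbb C^2$, which is an increasing union of bidiscs. We pass from one bidisc to the next in three steps.

1. Attach kinked discs that make the fundamental group of the complement of $L$ cyclic.
2. Enlarge the result to a contractible domain, using handles whose cores meet $L$ many times.
3. Enclose that domain in a bidisc without joining any two components of its intersection with $L$.

Each step preserves a Floer-theoretic property of the branched double cover.

Fatou–Bieberbach domains were used for knotting in [BKW, Ha]. Gompf observed that some exotic pairs embed in the standard pair [Go]. Step 1 follows Casson's construction of kinky handles, and Step 3 adapts an argument of Wold [Wo] that uses a shear trick of Buzzard and Forstnerič. The obstruction is in the spirit of Bižaca–Gompf and of end Floer homology [Ga, EHL].

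## 2. Tools

Put $L=\{w=0\}\subset\mathbb C^2$, $\pi(z,u)=(z,u^2)$, and $\widetilde A=\pi^{-1}(A)$. Diffeomorphisms preserving $L$ lift to these branched covers after an isotopy near $L$. We round corners without comment. Coefficients are integral unless stated.

We write *psh* for plurisubharmonic, *p-convex* for compact and polynomially convex, $\widehat X$ for the polynomial hull, and $d^c\varphi=d\varphi\circ i$. Let $\mathcal G$ be the group of polynomial automorphisms of $\mathbb C^2$ with Jacobian $1$.

We use two standard facts [St]. A function that is psh near a p-convex set containing $Y$ has the same maximum on $\widehat Y$ as on $Y$. *Rossi's principle* says that the closure of a relatively open set $O\subset\widehat X\setminus X$ lies in the hull of the boundary of $O$ in $\widehat X$.

**Lemma 2.1.** *If $X$ is p-convex, $A\subset L$ is compact, and $L\setminus(X\cup A)$ is connected, then $X\cup A$ is p-convex.*

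*Proof.* The polynomials $wf^n$, with $|f|<1$ on $X$, show that the hull lies in $X\cup L$. By Rossi's principle, any additional point lies in the hull of $(X\cup A)\cap L$. That set is p-convex. ∎

An *admissible domain* is a set $P=\{\varphi\le0\}$, where $\varphi$ is a smooth strictly psh exhaustion of $\mathbb C^2$ and $0$ is a regular value of both $\varphi$ and $\varphi|_L$. Such a $P$ is p-convex, and $P\cap L$ is a finite disjoint union of closed discs. Every p-convex set has arbitrarily small admissible neighborhoods.

By regularized maxima and perturbation, we may take $\varphi$ to be Morse, with finitely many critical points on distinct levels. We may also make a given admissible neighborhood $P'$ of $P$ a sublevel set. Critical points have index at most $2$, and $\varphi|_L$ has no local maxima.

The function $\varphi\circ\pi+\varepsilon|\cdot|^2$ shows that $\widetilde{P'}$ and $\mathbb C^2$ are obtained from $\widetilde P$ by attaching handles of index at most $2$. In particular,
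$$H^2(\widetilde P)=H^3(\widetilde P)=0,\tag{1}$$
and the complements of $P$ and $\widetilde P$ are connected and simply connected.

We quote three theorems.

**(AL) Andersén–Lempert approximation** [FR, Fo]. Let $X$ and $D$ be disjoint compact sets. Let $g_t$ be an isotopy of holomorphic embeddings of Jacobian $1$, starting at the identity, defined on a neighborhood of $D$ with simply connected components. Suppose that $g_t(D)$ misses $X$ and that $X\cup g_t(D)$ is p-convex for all $t$. Then the map equal to the identity near $X$ and to $g_1$ near $D$ is a uniform limit, on a neighborhood of $X\cup D$, of elements of $\mathcal G$.

The approximants are polynomial for the usual reason. The generating field is Hamiltonian, so Oka–Weil approximates its Hamiltonian by sums of powers of linear forms. These generate polynomial shears.

**(E) Eliashberg's surrounding theorem** [CE, Chapter 8]. Let $P=\{\varphi\le0\}$ be as above. Let $\Delta$ be the stable disc, down to $\partial P$, of the lowest critical point outside $P$, for the gradient in the Levi metric. Every neighborhood of $P\cup\Delta$ contains a neighborhood that is a regular sublevel set of a strictly psh Morse exhaustion with the same critical points as $\varphi$.

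**(U) Topological unknotting** ([Ve] and [FQ, Theorem 11.7A]; see [Te, Theorem 4.1]). Let $V\subset\mathbb R^4$ be a smooth proper plane and let $(B_n)$ be a compact exhaustion of $\mathbb R^4$. Suppose that linking with $V$ identifies the fundamental groups of $\mathbb R^4\setminus V$ and of all the connected sets $\mathbb R^4\setminus(V\cup B_n)$ with $\mathbb Z$. Then $V$ is topologically ambient isotopic to the standard plane.

The construction starts from the following domain.

**Lemma 2.2.** *There is an admissible domain $K$, contained in a round ball disjoint from $L$, whose boundary is $0$-surgery on a nontrivial slice knot.*

*Proof.* A Legendrian mirror of $9_{46}$ with $tb=-1$ bounds a decomposable Lagrangian disc. Its contact $(+1)$-surgery, which is smooth $0$-surgery, therefore has a Stein filling $K$ [CET, Theorem 1.1]. Attaching the Stein handle that cancels this surgery exhibits $K$ as a sublevel set in a Stein filling of $S^3$.

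Every Stein filling of $S^3$ is deformation equivalent to the round ball [CE, Chapter 16]. A Weinstein homotopy starting at a Stein domain is realized, up to diffeotopy and target reparametrization, by strictly psh functions for the fixed complex structure [CE, Theorem 1.1 and Chapter 15]. So $K$ is diffeomorphic to a regular sublevel set of a strictly psh function on the round ball. Extend this function to an exhaustion and translate the ball off $L$. ∎

Fix $K$ and write $\widetilde K=K_0\sqcup K_1$. Both pieces are copies of $K$.

## 3. Good manifolds

Fix an orientation of the source of $\pi$. It will be specified in §6, and nothing before then depends on the choice.

We use $\widehat{HF}$ with $\mathbb Z/2$ coefficients. For a cobordism $W$ with a path joining its basepoints, $F_W$ denotes the induced map, summed over all spin$^c$ structures. If $W$ is a $\mathbb Z/2$-homology cobordism between closed connected 3-manifolds, built from 1- and 2-handles, then $F_W$ is injective [DLVW, §4].

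Let $kT$ be the connected sum of $k$ right-handed trefoils.

**Lemma 3.1.** *Let $c$ be a rationally null-homologous knot in a closed connected oriented 3-manifold $Y$, with a framing of rational self-linking $\lambda$. The 2-handle map $\widehat{HF}(Y)\to\widehat{HF}(Y_\lambda(c))$ is injective if $\lambda$ is sufficiently negative. It is also injective if $c$ is a copy of $kT$ in a ball and $\lambda\le2k-2$.*

*Proof.* By the surgery exact triangle, it suffices to show that $F_W=0$, where $W:Y_{\lambda+1}(c)\to Y$ is the reversed trace. In $W$ the knot $c$ bounds a disc $\Sigma$ with $[\Sigma]^2=-(\lambda+1)$.

Suppose $\xi\ne0$ is in the image of $F_{W,\mathfrak t}$. The relative adjunction inequality of Hedden and Raoux [HR, Theorem 1] gives
$$\langle c_1(\mathfrak t),[\Sigma]\rangle+[\Sigma]^2+2\tau_\xi(c)\le0 .$$
Here $\tau_\xi(c)$ is the lowest level of the knot filtration that carries $\xi$. Both it and $[\Sigma]$ are defined using a fixed rational Seifert surface.

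Adding the inequality for the opposite orientation of $\Sigma$ gives $\tau_\xi(c)+\tau_\xi(-c)\le\lambda+1$. The left side is bounded below independently of $\xi$ and $\lambda$. For a local copy of $kT$ it equals $2k$. ∎

**Definition.** A compact oriented 4-manifold $M$ with $K_0\subset\operatorname{int}M$ is *good* if it embeds, preserving orientation, in the interior of a compact connected oriented 4-manifold $Z$ with connected boundary such that:

- **(a)** $\operatorname{Tors}H_1(\partial Z)\to H_1(Z)$ is onto;
- **(b)** for some basepoint path, the cobordism $Z\setminus\operatorname{int}K_0$ induces a map $\widehat{HF}(\partial K_0)\to\widehat{HF}(\partial Z)$ of rank at least $2$.

A compact set $A\supset K$ in the target of $\pi$ is *good* if $\widetilde A$ has a good neighborhood. Goodness passes to compact subsets containing $K$.

**Lemma 3.2.** *The union $A_1$ of $K$ and the closed unit disc of $L$ is p-convex and good.*

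*Proof.* Lemma 2.1 gives p-convexity. With either orientation, $\partial K_0=S^3_0(\kappa)$ for a nontrivial slice knot $\kappa$. Form $Z$ by attaching a collar and then a 2-handle along a $(-1)$-framed meridian. Then $\partial Z=S^3_1(\kappa)$. Also $H_1(Z)=0$, since the meridian generates $H_1(K_0)$.

The dimension of $\widehat{HF}(\partial Z)$ is odd. It is not $1$, because a knot with an L-space surgery has $|\tau|$ equal to its genus [OS]. By the exact triangle, the map in (b) has cokernel of dimension at most $1$. So its rank is at least $2$.

The rest of $\widetilde{A_1}$ has a neighborhood that embeds in a 4-ball in the collar. ∎

**Lemma 3.3.** *Let $M$ be good, with $H^2(M)=H^3(M)=0$, and let $c=\bigcup c_i$ be a framed link in $\partial M$. The following manifolds are good.*

1. *$M$ with any 0- and 1-handles attached.*
2. *$M$ with 2-handles attached along the knots $c_i\#kT$, with the given framings, for all large $k$.*
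3. *$M$ with $F\times D^2$ attached along $c$, for every connected oriented surface $F$ of sufficiently large genus with $\partial F=c$.*
4. *If $M$ is connected, any $M'$ obtained from it by attaching 1- and 2-handles such that $H_2(M',M;\mathbb Z/2)=0$.*

*Proof.* Put $C=Z\setminus\operatorname{int}M$. We have $H_j(Z,C)\cong H^{4-j}(M)=0$ for $j=1,2$. Thus $C$ is connected and $H_1(C)\cong H_1(Z)$. The handles in part 1 embed in $C$, which proves that part. We may now assume that $M$, and hence $\partial M$, is connected.

*Removing 3-handles.* Build $C$ on $\partial M$ from handles of index $1,2,3$, in order, and discard the 3-handles. This preserves $H_1(Z)$ and adds $S^1\times S^2$ summands to $\partial Z$, so (a) persists. The basepoint path can be isotoped to cross the new boundary once. The old map then factors through the new one, so (b) persists.

*Moving a link to the top.* Let $M_1$ be $M$ with $m\ge0$ one-handles attached, and let $e=\bigcup e_i$ be a framed link in $\partial M_1$. Attaching the handles of $C$ to $M_1$ gives
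$$Z_1=M_1\cup C_1=Z\,\natural\,m(S^1\times B^3),\qquad H_1(C_1)\cong H_1(Z)\oplus\mathbb Z^m .$$
By general position, disjoint annuli in $C_1$ carry $e$ to a framed link $e'\subset\partial Z_1$.

The kernel of $H_1(\partial Z_1)\to H_1(C_1)$ is generated by the belt circles of the 2-handles of $C_1$. Isotoping $e_i$ across an attaching circle, before that handle is attached, changes $[e_i']$ by plus or minus its belt circle. By (a), we can therefore arrange
$$[e_i']\in\operatorname{Tors}H_1(\partial Z)\oplus\mathbb Z^m.\tag{2}$$
The manifold obtained by attaching handles to $Z_1$ along $e'$ contains the one obtained by attaching them to $M_1$ along $e$. The same holds after tying local knots in both links.

*Part 2.* Take $m=0$ and $e=c$. Attach handles along the $c_i'$ one at a time, lowering the given framings by large positive integers $n_i$. The remaining components stay rationally null-homologous, and Lemma 3.1 makes each map injective.

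Let $k$ satisfy $2k-2\ge\max n_i$. Next to each $c_i'$, attach an $n_i$-framed handle along a local copy of $kT$. These maps are also injective. Sliding the first handle over the second produces $c_i'\#kT$ with the original framing. So the resulting manifold $Z'$ contains the manifold in part 2.

*Part 4.* Let $M_1$ consist of $M$ and the $m$ one-handles of $M'$. The cellular boundary map from the 2-handles to the 1-handles is injective mod $2$. Add further 2-handles to $M'$ so that it becomes invertible mod $2$. Let $e$ be the attaching link, and form $Z'\supset M'$ by attaching handles along $e'$. The cobordism from $\partial Z$ to $\partial Z'$ induces an injection by [DLVW].

*Verification of (a) and (b).* In both cases (b) holds for $Z'$. Put $W=Z'\setminus\operatorname{int}Z$. The map $H_1(\partial Z')\to H_1(W)$ is onto, because $W$ has only 1- and 2-handles. It is a rational isomorphism: in part 2 all the rational self-linkings are nonzero, and in part 4 $W$ is a rational homology cobordism. Hence it maps torsion onto torsion.

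The group $H_1(Z')$ is generated by the images of $\operatorname{Tors}H_1(\partial Z)$ and $\mathbb Z^m$. By (2) and the nonsingularity of the boundary map, these are torsion in $H_1(W)$. So (a) holds for $Z'$.

*Part 3.* In the manifold of part 2, the $c_i$ bound disjoint genus $k$ surfaces outside $M$ over which their framings extend. Tube these together and add trivial genus. ∎

## 4. Enclosing a good set in a bidisc

**Proposition 4.1.** *Every good p-convex set $A$ lies in the interior of a contractible good admissible domain.*

*Proof.* Choose a good admissible neighborhood $P=\{\varphi\le0\}$ of $A$. If $\varphi$ has no critical points outside $P$, then $P$ is contractible. Otherwise we reduce their number.

Let $\Delta$ be as in (E). We will find an automorphism $\psi$, arbitrarily close to the identity near $P$, such that $\psi(P\cup\Delta)$ is good. Applying (E) to $\varphi\circ\psi^{-1}$ then gives a good admissible neighborhood of $A$ with fewer critical points outside.

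For $\psi$ this close to the identity, $\psi(P)$ is identified with $P$ by a small diffeomorphism that preserves $L$ and is the identity near $K$.

If $\dim\Delta\le1$, a small translation moves $\Delta$ off $L$. Apply Lemma 3.3(1).

If $\dim\Delta=2$, first translate slightly so that $\partial\Delta$ misses $L$. Lift this framed circle to a framed link $c\subset\partial\widetilde P$. Let $g$ be the genus threshold for $c$ in Lemma 3.3(3).

Choose $2g+2$ interior points of $\Delta$. Move them through $\mathbb C^2\setminus P$ to points of $L$, turning the tangent planes of $\Delta$ to be transverse to $L$. By (AL) and a generic small translation, we obtain $\psi$ such that $\psi(\Delta)$ meets $L$ transversally in $n\ge2g+2$ points.

As a pair with $L$, a regular neighborhood of $\psi(P\cup\Delta)$ is
$$(P,P\cap L)\ \cup\ (D^2\times D^2,\ \{n\text{ points}\}\times D^2).$$
The framed attaching circle is unchanged up to isotopy in $\partial P\setminus L$. The branched cover is therefore $\widetilde P\cup(F\times D^2)$, attached along $c$, where $F$ is the double cover of a disc branched at $n$ points. Its genus is at least $g$, so this manifold is good. ∎

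A *box* for $\Phi=(p,q)\in\mathcal G$ is a set $B=\{|p|\le r,\ |q|\le s\}$, with $s\ge r$, such that:

- $p|_L$ is nonconstant and its critical points are nondegenerate;
- their critical values are distinct, and none has modulus $r$;
- $|q|<s$ on $L\cap\{|p|\le r\}$.

We call $r$ the radius. A small strictly convex smoothing of a box, in the coordinates $(p,q)$, is admissible and has the same type as a pair with $L$. So the handle statements of §2 apply to boxes.

**Proposition 4.2.** *Let $P$ be admissible, and let $\Phi=(p,q)\in\mathcal G$ have $p|_L$ nonconstant. There are $\Phi'\in\mathcal G$, arbitrarily close to $\Phi$ on $P$, and a box $B$ for $\Phi'$ of arbitrarily large radius, such that $P\subset\operatorname{int}B$ and distinct components of $P\cap L$ lie in distinct components of $B\cap L$.*

*Proof.* Take any $r>\max_P(|p|,|q|)$, and take $R$ with $P\subset\{|z|<R\}$. Choose a nonempty finite union $\ell\subset L\setminus P$ of disjoint properly embedded real lines that separates any two components of $P\cap L$. Each line is to consist of an arc crossing the disc $|z|\le R$ and two radial rays with arguments in $\pi\mathbb Q$.

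*The arcs.* Surround the arcs by disjoint closed Jordan domains in $L\setminus P$. Shrink these conformally, using Riemann maps. Then translate them one at a time through $L\setminus P$ into $\{|p|>r\}$. If $g_t$ is this isotopy, then $(z,w)\mapsto(g_t(z),w/g_t'(z))$ has Jacobian $1$.

By Lemma 2.1 and (AL), there is $\psi\in\mathcal G$, close to the identity near $P$, such that $f=p\circ\psi$ satisfies $|f|>r$ on the arcs. Precomposing with a small linear shear, we may assume that $w^{\deg f}$ occurs in $f$. Then for some $C>0$,
$$|f(z,w)|>r\quad\text{whenever }|w|\ge C(1+|z|).$$

*The rays.* For fixed $z$, the set $\{w:|f(z,w)|>r\}$ is connected, by the maximum principle. Hence there is a continuous function $\gamma$ on the rays such that

- $\gamma=0$ at their initial points,
- $|f(z,\gamma(z))|>r$ everywhere, and
- $\gamma(z)=2C(1+|z|)$ for $|z|\ge R+1$.

Indeed, choose a suitable path in the fiber over each initial point and traverse it over a very short initial segment of the ray.

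Extend $\gamma$ by zero to the disc $|z|\le R$. By Mergelyan's theorem, approximate it by a polynomial $h_0$ on the disc together with the rays up to radius $R+3$. Put
$$h(z)=h_0(z)+\bigl(z/(R+2)\bigr)^N,$$
where $N$ is large and $z^N$ is positive on the rays.

The added term is negligible for $|z|\le R+1$. On the rays it is positive, and it dominates $|h_0|+C(1+|z|)$ for $|z|\ge R+3$. Thus $h$ is small on the disc and $|f(z,h(z))|>r$ on all of $\ell$.

Set $(p',q')(z,w)=\Phi\circ\psi(z,w+h(z))$. This is close to $\Phi$ on $P$, and $|p'|>r$ on $\ell$. The polynomial $p'|_L$ is nonconstant for large $N$. So the components of $P\cap L$ are separated by compact Jordan curves on which $|p'|>r$.

This last property survives replacing $p'$ by $p'+\varepsilon q'$ and slightly increasing $r$. A plane algebraic curve other than a line has finitely many flexes and bitangents. Generic choices therefore give the conditions on critical points. Finally take $s$ large. ∎

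**Lemma 4.3.** *Suppose in Proposition 4.2 that $P$ is contractible and meets $L$. Then $H_2(\widetilde B,\widetilde P;\mathbb Z/2)=0$. If $P$ is good, so is $B$.*

*Proof.* With $\mathbb Z/2$ coefficients, the transfer sequence of the branched cover contains
$$H_2\bigl(B,P\cup(B\cap L)\bigr)\to H_2(\widetilde B,\widetilde P)\to H_2(B,P).$$
The last group vanishes. The first is $H_1(P\cup(B\cap L))$. It also vanishes, because each component of $B\cap L$ is a disc meeting $P$ in at most one disc. Since $\widetilde P$ and $\widetilde B$ are connected, we can cancel 0-handles and apply Lemma 3.3(4). ∎

## 5. A polynomially convex kink

In this section $\zeta=x+iy$, with $x,y\in\mathbb R^2$.

**Lemma 5.1.** *Let $\varphi$ be a smooth strictly psh exhaustion of $\mathbb C^2$. Let $\Lambda$ be a smooth surface, closed in $\{\varphi>a\}$, on which $d^c\varphi$ restricts to zero. Then for $b>a$ the set*
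$$X=\{\varphi\le a\}\cup(\Lambda\cap\{\varphi\le b\})$$
*is p-convex.*

*Proof.* The surface $\Lambda$ is Lagrangian for $dd^c\varphi$, hence totally real. Suppose $\widehat X\ne X$. Let $S$ be the closure of $\widehat X\setminus X$, and let $o$ maximize $\varphi$ on $S$. Then $a<\varphi(o)\le b$. For a small coordinate ball $U$ about $o$, Rossi's principle gives
$$S\cap U\subset\text{hull of }(S\cap\partial U)\cup(\Lambda\cap\overline U).\tag{3}$$
If $o\notin\Lambda$, the psh function $\varphi-\eta|\zeta-o|^2$, with $\eta>0$ small, contradicts (3).

So $o\in\Lambda$. Complexifying a Taylor polynomial of a parametrization of $\Lambda$ gives holomorphic coordinates centered at $o$ in which $\Lambda$ is a graph $y=O(|x|^6)$. Put $U_r=\{|\zeta|<r\}$. Since $d\varphi$ vanishes on $iT\Lambda$,
$$\varphi-\varphi(o)=v\cdot x+Q_1(x)+Q_2(y)+O(|\zeta|^3).$$
Here $v$ is real, and $Q_1,Q_2$ are real quadratic forms whose sum is positive definite.

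Put $f_0=v\cdot\zeta+Q_1(\zeta)-\eta(\zeta_1^2+\zeta_2^2)$. Then
$$\varphi-\varphi(o)-\operatorname{Re}f_0=(Q_1+Q_2)(y)+\eta|x|^2-\eta|y|^2+O(|\zeta|^3).$$
For small $\eta>0$ there is thus a $\delta>0$ with $\operatorname{Re}f_0\le-2\delta|\zeta|^2$ on $S$ near $o$.

For small $r$ put $f_j=f_0+\delta r\zeta_j$, $j=1,2$. All three polynomials have real coefficients. Each maps $(S\cap\partial U_r)\cup(\Lambda\cap\overline U_r)$ into
$$\{\operatorname{Re}\le-\delta r^2\}\cup\{|\operatorname{Im}|\le Cr^6\}\subset\mathbb C .$$
This set has no bounded complementary component. By (3), it also contains $f_j(S\cap U_r)$.

Put $\rho=r^{5/2}$. On $\overline U_\rho$ we have $|f_j|<\delta r^2$, so $|\operatorname{Im}f_j|\le Cr^6$ on $S\cap\overline U_\rho$ for $j=0,1,2$. Subtracting gives $|y|=O(r^5)$ there. Hence $\operatorname{dist}(\cdot,\Lambda)=O(\rho^2)$ on $S\cap\overline U_\rho$.

Choose a smooth $\chi\ge0$ that vanishes near $0$ and equals $1$ on the unit sphere. For a small fixed $\eta'>0$ and all small $\rho$, the function
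$$\operatorname{dist}(\zeta,\Lambda)^2-\eta'\rho^2\chi(\zeta/\rho)$$
is psh near $\overline U_\rho$. It is nonpositive on $\Lambda$ and on $S\cap\partial U_\rho$. By (3), $S\subset\Lambda$ near $o$. As $\varphi\le b$ on $S$, this gives $S\subset X$ near $o$, contradicting the definition of $S$. ∎

**Lemma 5.2.** *There are a closed set $\Gamma\subset\mathbb C^2$ and a closed round ball $\mathbb B$ centered at $0$ with these properties.*

1. *$\Gamma$ agrees with $\mathbb R^2$ near $\partial\mathbb B$ and outside $\mathbb B$.*
2. *The intersection of $\Gamma$ with any larger concentric closed ball is p-convex.*
3. *The circle $\Gamma\cap\partial\mathbb B$ is null-homotopic in $\Gamma\cap\mathbb B$.*
4. *$\Gamma$ misses a smoothly unknotted proper disc $E\subset\mathbb B$ whose boundary forms a Whitehead link with that circle.*

*Proof.* Let $h$ be a smooth nonincreasing function, equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. Require $|th'(t)|$ and $|t^2h''(t)|$ to be small, and $h'\ne0$ where $h=1/2$. Then
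$$\varphi=|\zeta|^2-2h(|\zeta|)\operatorname{Re}(\zeta_1^2+\zeta_2^2)=(1-2h)|x|^2+(1+2h)|y|^2$$
is strictly psh. The origin is a critical point of index $2$. Every other critical point has $y=0$ and $1-2h=|x|h'<0$, so its value is negative. Choose $a<0$ above all these values and put $Q=\{\varphi\le a\}$.

By the symmetry $\zeta\mapsto-\bar\zeta$, the unstable manifold of the origin for the Levi-metric gradient is $i\mathbb R^2$. Let $E_0$ be its intersection with the unit ball. The complement of $E_0$ in that ball retracts onto $Q$ along the flow. Thus linking with $E_0$ identifies $\pi_1(Q)$ with $\mathbb Z$.

The Kauffman bounds for the Thurston–Bennequin numbers of the two mirror-image Whitehead links are $-2$ and $-5$. This bound is sharp for two-bridge links [Ng]. Since the linking number is zero, one Whitehead link has a Legendrian representative whose components both have $tb=-1$. Each component is Legendrian isotopic to the standard unknot [EF]. We may therefore write this link as $\partial E_0\cup c\subset S^3$. Choose a Legendrian isotopy $c_s$ equal to $c$ for $s\le1$ and to $\mathbb R^2\cap S^3$ for $s\ge2$.

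For small $\varepsilon>0$, let $\Lambda$ consist of the gradient trajectories from $\partial Q$ to $c$, followed by $\bigcup_{t\ge0}e^tc_{\varepsilon t}$. Put $\Gamma=Q\cup\Lambda$ and take $\mathbb B$ large.

Property 1 is clear. Property 3 holds because $c$ has linking number zero with $\partial E_0$. For property 4, extend $E_0$ by the trace of $\partial E_0$ under an ambient isotopy extending $c_s$.

It remains to prove property 2. The gradient is a Liouville field and $c$ is Legendrian. Hence $\lambda=d^c\varphi|_{T\Lambda}$ vanishes except where $1\le\varepsilon t\le2$. After rescaling any part of that region to unit size, $\Lambda$ is $O(\varepsilon)$-close in each $C^k$ norm to a Lagrangian cone over some $c_s$. In the same sense, $\lambda=O(\varepsilon)$.

These cones form a compact family. So $(\zeta,v)\mapsto\zeta+iv$, for $v\in T_\zeta\Lambda$ and $|v|\le\delta|\zeta|$, is a tubular neighborhood of that region, with $\delta$ independent of $\varepsilon$. Define
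$$\varphi_1(\zeta+iv)=-\lambda(v)\,\chi(|v|/|\zeta|),$$
where $\chi$ is a cutoff equal to $1$ near $0$ and supported in $[0,\delta)$. Extend $\varphi_1$ by zero.

The second derivatives of $\varphi_1$ are $O(\varepsilon)$, and $d^c\varphi_1|_{T\Lambda}=-\lambda$. For small $\varepsilon$, Lemma 5.1 applies to $\varphi+\varphi_1$, whose large sublevel sets are round balls. ∎

Suppose a p-convex set $X$ agrees with $\mathbb R^2$ in $\{|\zeta|<3\}$, in some complex affine coordinates. To *insert a kink* is to replace $X\cap\varepsilon\mathbb B$ by $\varepsilon(\Gamma\cap\mathbb B)$. Call the result $X_\varepsilon$.

**Lemma 5.3.** *For small $\varepsilon$, the set $X_\varepsilon$ is p-convex.*

*Proof.* Since $X$ has arbitrarily small p-convex neighborhoods, $\widehat{X_\varepsilon}$ lies in any given neighborhood of $X$ for small $\varepsilon$.

Take a smooth $\chi\ge0$ with $\chi(1)=0$ and $\chi(1/2)=\chi(2)=1$. Fix $\eta>0$ such that $u=|y|^2-\eta\chi(|\zeta|)$ is psh on $\mathbb C^2$; we take $\chi$ constant near $0$ and near infinity. For small $\varepsilon$, $u$ is negative where $\widehat{X_\varepsilon}$ meets the spheres of radii $1/2$ and $2$. It is nonpositive on $X_\varepsilon$ between them.

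By Rossi's principle, $u\le0$ on the hull in this shell. So the hull meets the unit sphere only in $\mathbb R^2$.

Apply Rossi's principle on each side of the unit sphere. Inside, the hull is contained in the p-convex set $\varepsilon\Gamma\cap\{|\zeta|\le1\}$. Outside, it is contained in $\widehat X=X$. ∎

## 6. Making the fundamental group cyclic

We first describe the smooth effect of kinks. The exterior of $E$ in $\mathbb B$ is $S^1\times B^3$, and $\mathbb B$ is recovered from it by attaching a cancelling 2-handle. Changing that handle's framing by $\pm1$ gives another 4-ball $\mathbb B'$, which still contains $\Gamma\cap\mathbb B$.

The boundary changes by $\mp1$-surgery on $\partial E$. For one choice of sign, this turns the other component of the Whitehead link into a trefoil $J\subset\partial\mathbb B'$. The Seifert framing is preserved, since the linking number is zero.

Complex affine maps and the local inverses of $\pi$ preserve complex orientations. Thus all kinks and their lifts give trefoils of the same handedness. **We orient the source of $\pi$ so that these trefoils are right-handed.**

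Now insert $k$ kinks in the core of a 2-handle attached along a framed knot $c$. View the handle as $k$ copies of $\mathbb B$ together with $D_k\times D^2$, where $D_k$ is a disc with $k$ holes. Replace each $\mathbb B$ by $\mathbb B'$. The piece $D_k\times D^2$ consists of $k$ one-handles, which cancel the balls, and one 2-handle attached along $c\#kJ$ with the original framing. Consequently:

**(K)** *A neighborhood of the core with $k$ kinks embeds, relative to the manifold it is attached to, in the result of attaching a 2-handle along $c\#kJ$ with the original framing.*

**Proposition 6.1.** *Let $B$ be a good box and $D\subset L$ a compact set. There is a good p-convex set $A\supset B\cup D$ such that, for every neighborhood $N$ of $A$, the image of*
$$\pi_1(\partial B\setminus L)\to\pi_1\bigl(N\setminus(L\cup\operatorname{int}B)\bigr)$$
*is cyclic.*

*Proof.* We use the coordinates $(p,q)$ of the box and the usual braid monodromy description of $L$; see [Ru].

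*Thimbles.* Join the circle $|p|=r$ to the critical values of $p|_L$ outside it by disjoint arcs $\alpha_j$. Over each point of $\alpha_j$ take a vanishing arc in the fiber. It joins the two points of $L$ that collide at the critical value, and avoids the other points of $L$. Choose these arcs smoothly, with the initial one in $|q|<s$.

Their union is a half-disc $\theta_j$. Its boundary consists of an arc in $\partial B$ and the arc $a_j=\theta_j\cap L$. Make part of $\alpha_j$ straight, and let the vanishing arcs over that part contain a fixed straight segment. Then $\theta_j$ contains a flat totally real piece away from $B\cup L$.

The set $X=B\cup\bigcup\theta_j$ is p-convex. Indeed, $p(X)$ is a disc with arcs attached, so it is p-convex and contains $p(\widehat X)$. By Mergelyan's theorem, the closed disc and each remaining point of $p(X)$ are peak sets for the uniform closure of the polynomials on $p(X)$. Multiplying by high powers of a peak function shows that the part of $\widehat X$ over such a set is the hull of the part of $X$ over it. These parts are $B$, arcs in complex lines, and points. All are p-convex.

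*Kinks.* Let $M$ be a regular neighborhood of $B\cup\bigcup a_j$. Then $\widetilde M$ is $\widetilde B$ with 1-handles attached. So it is good and satisfies (1).

Outside $M$, each $\theta_j$ is the core of a 2-handle disjoint from $L$. It lifts to two such handles. Choose $k$ as in Lemma 3.3(2) for the lifted attaching link. Insert $k$ kinks in the flat part of each $\theta_j$, and call the result $X'$. It is p-convex by Lemma 5.3, and good by (K).

*Adding $D$.* The set $X'\cap L=(B\cap L)\cup\bigcup a_j$ is a deformation retract of $L$, since $p(X)$ contains all the critical values. Thus a small good neighborhood of $X'$ meets $L$ in a disc. An ambient isotopy preserving $L$ and supported off $X'$ stretches this disc over any given compact subset of $L$.

Let $A$ be the union of $X'$ and a closed round disc in $L$ containing $D\cup(X'\cap L)$. By the preceding paragraph $A$ is good. By Lemma 2.1 it is p-convex.

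*The fundamental group.* Let $\mathsf F$ be the free fundamental group of the punctured fiber $\{p=r,\ |q|\le s\}\setminus L$. Let $\beta_0$ be the braid monodromy around $|p|=r$. Then $\pi_1(\partial B\setminus L)$ is the quotient of $\mathsf F$ by the relations $x=\beta_0(x)$. Let $\varrho$ be the induced map from $\mathsf F$ to $\pi_1(N\setminus(L\cup\operatorname{int}B))$. Thus $\varrho\beta_0=\varrho$.

Consider the two meridians at the ends of the initial vanishing arc of $\theta_j$, based along that arc. They become homotopic when slid to the critical point, where the local complement of $L$ has group $\mathbb Z$. This homotopy lies in $\theta_j$ together with a small neighborhood of $a_j$. By Lemma 5.2(3), it can be rerouted through the kinks. Hence $\varrho\beta_j=\varrho$, where $\beta_j$ is the corresponding half twist.

The monodromy $\beta_\infty$ around a large circle is a product of $\beta_0$ and the $\beta_j$. So $\varrho$ factors through the quotient of $\mathsf F$ by $x=\beta_\infty(x)$. This quotient is the group of the link at infinity of $L$ in the coordinates $(p,q)$.

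It is also the fundamental group of the complement of $L$ outside any sufficiently large box, and inclusions among these complements induce isomorphisms. Comparison with the cofinal family of round balls in the coordinates $(z,w)$ shows that it is $\mathbb Z$. ∎

## 7. Proofs of the theorems

### Theorem A for $\mathbb C$

Start with $A_1$ from Lemma 3.2 and $\Phi_0=\mathrm{id}$. Given a good p-convex $A_n$ and $\Phi_{n-1}$, proceed as follows.

1. Proposition 4.1 gives a contractible good admissible neighborhood $P_n$ of $A_n$.
2. Proposition 4.2 gives $\Phi_n\in\mathcal G$ with $|\Phi_n-\Phi_{n-1}|<2^{-n}$ on $P_n$, and a box $B_n$ for $\Phi_n$ of radius at least $n$, with $P_n\subset\operatorname{int}B_n$. It is good by Lemma 4.3.
3. Proposition 6.1 gives $A_{n+1}$, containing $B_n$ and the disc of radius $n$ in $L$.

Then $\Omega=\bigcup B_n$ is a domain containing $L$.

**The domain is $\mathbb C^2$.** The $\Phi_n$ converge locally uniformly on $\Omega$ to a map $\Phi$ of Jacobian $1$. It is injective by Hurwitz's theorem. Since $|\Phi-\Phi_n|<1$ on $B_n$, a degree argument shows that $\Phi(B_n)$ contains the bidisc of radius $n-1$. Thus $\Phi:\Omega\to\mathbb C^2$ is biholomorphic, and $\Phi|_L$ is a proper holomorphic embedding of $\mathbb C$. It remains to study the pair $(\Omega,L)$.

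**The pair is topologically standard.** Put $B_0=\varnothing$ and $G_n=\pi_1(\Omega\setminus(L\cup\operatorname{int}B_n))$. Any loop in this space lies in some $B_m$ with $m>n$.

Use a generic strictly psh function having $B_n$ and $B_m$ as sublevel sets. Its critical points have index at most $2$, and those of its restriction to $L$ have index at most $1$. The exterior of $L$ in $B_m\setminus\operatorname{int}B_n$ is therefore built from handles of index at most $2$ [GS, §6.2]. Turning it upside down shows that it is connected and that its fundamental group is generated by $\pi_1(\partial B_m\setminus L)$.

By Proposition 6.1, the image of this last group in $G_n$ is cyclic. It contains a meridian, so linking number maps it isomorphically onto $\mathbb Z$. Hence linking number is an isomorphism $G_n\to\mathbb Z$ for every $n\ge0$.

By (U), the plane $\Phi(L)$ is topologically standard. In particular $\widetilde\Omega$ is homeomorphic to $\mathbb R^4$.

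**The pair is smoothly nonstandard.** Suppose $\widetilde\Omega$ were diffeomorphic to $\mathbb R^4$. Then $K_0$ would lie in the interior of a smooth closed 4-ball $\mathcal D\subset\widetilde{B_n}$ for some $n$.

The set $\mathbb C^2\setminus K_0$ is simply connected, because $\mathbb C^2\setminus\widetilde K$ is simply connected and $\pi_1(\partial K_1)\to\pi_1(K_1)$ is onto. By van Kampen's theorem along the sphere $\partial\mathcal D$, so is $\mathcal D\setminus K_0$.

Let $Z$ witness the goodness of $B_n$. The basepoint path in $Z\setminus\operatorname{int}K_0$ can now be isotoped to cross $\partial\mathcal D$ exactly once. The cobordism map then factors through $\widehat{HF}(S^3)=\mathbb Z/2$, contradicting (b).

Thus $\widetilde\Omega$ is an exotic $\mathbb R^4$. The branched double cover of the standard plane is the standard $\mathbb R^4$, so $\Phi(L)$ is exotic. ∎

### Theorem A for the disc

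Fix $x_0\in L\setminus A_1$. We repeat the construction, keeping every set disjoint from $x_0$.

- In Proposition 4.1, generic translations keep the stable discs off $x_0$.
- In Proposition 4.2, let $\ell$ pass through $x_0$. Choose the final perturbation so that $p'(x_0)$ is a regular value of $p'|_L$, of modulus greater than the radius.
- In Proposition 6.1, choose the $\alpha_j$ to avoid $p(x_0)$, and take $A=X'$.

Put $V=\Omega\cap L$. It is connected, since each $A_{n+1}\cap L$ is connected. It is simply connected, since each $B_n\cap L$ is a union of disjoint discs. It omits $x_0$, so it is biholomorphic to the unit disc. The three arguments above apply unchanged to $(\Omega,V)$. ∎

### Theorem B

Replace $K$ by a round circle in an affine totally real plane, inside a ball disjoint from $L$. It is p-convex. Let $K_0$ be one oriented lift, let $\sigma$ be the deck involution, and put $\xi=[K_0]-[\sigma K_0]$. Thus $\sigma_*\xi=-\xi$.

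Call a compact set $A\supset K$ *essential* if $\xi$ is nonzero in the rational first homology of some neighborhood of $\widetilde A$. The union $A_1$ of $K$ and the unit disc of $L$ is essential. We repeat the construction with "essential" in place of "good".

In Proposition 4.1, attaching 0- and 1-handles is injective on $H_1$. Attaching $F\times D^2$, with $F$ connected, kills only multiples of $[\partial F]$. That class is $\sigma$-invariant, so $\xi$ survives. By Lemma 4.3, it also survives the passage from $P_n$ to $B_n$.

In place of Proposition 6.1, let $A_{n+1}$ be the union of $B_n$ and a disc in $L$, centered at $0$, that has radius at least $n$ and contains $B_n\cap L$. This set is p-convex by Lemma 2.1. Up to homotopy, $\widetilde{A_{n+1}}$ is $\widetilde{B_n}$ with arcs attached, so $\xi$ survives again.

As before, we obtain $\Omega\cong\mathbb C^2$ containing $L$. Now $H_1(\widetilde\Omega;\mathbb Q)\ne0$. If $\pi_1(\Omega\setminus L)$ were abelian, it would be infinite cyclic and generated by a meridian. Then $\widetilde\Omega$ would be simply connected, a contradiction. ∎
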